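\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\ep}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\psum}{\sideset{}{'}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title[Conductance of open hyperbolic surfaces]
{Weak localization and conductance fluctuations for open hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

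\section{Introduction}

\subsection{Statement of the results}

In this paper we determine the quantum correction to the conductance of a chaotic cavity. The cavities are random hyperbolic surfaces of large genus, the leads are their funnels, and the Hamiltonian is the Laplacian with Aharonov--Bohm fluxes. There is no disorder potential: the classical motion is the geodesic flow. We prove that the correction is asymptotically Gaussian, and we compute its mean and variance for every value of the ratio of the Ehrenfest time to the dwell time.

Take $2n$ copies of the right-angled hexagon with three alternate sides of length $\ep$. Glue the $6n$ other sides, which we call long, in pairs, uniformly at random and respecting orientations. Attaching funnels to the boundary geodesics gives a convex co-compact surface $X$. We want wide leads, so we condition on the event that all boundary geodesics have length at least $\ep^{-2}$. Its probability has a positive limit as $n\to\infty$.

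The first lead is the funnel attached to a marked short side, and the second lead is the union of the other funnels. They carry fractions $p$ and $q=1-p$ of the boundary length. The dimension $\delta$ of the limit set depends only on $\ep$, and the \emph{dwell time} is
\[
\tau=\frac1{1-\delta}\sim\frac{\pi^2}{3\ep},\qquad \ep\to0 .
\]

The fluxes are described by a uniformly distributed character $\theta$ of $\pi_1(X)$. It takes values in $\{\pm1\}$ (time reversal symmetry, $\beta=1$) or in $U(1)$ (no such symmetry, $\beta=2$). Let $S_\theta(s)$ be the scattering matrix of the Laplacian twisted by $\theta$, and let $\Pi_1,\Pi_2$ be the projections on the leads. The conductance at energy $\frac14+T^2$ and its classical value are
\[
g=\big\|\Pi_2\,S_\theta(\tfrac12+iT)\,\Pi_1\big\|_{\rm HS}^2,\qquad
g_{\rm cl}=\frac{T\tanh\pi T}{2\pi}\,V_{12},
\]
where $V_{12}$ is the Liouville measure of the set of geodesics going from the first lead to the second.

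\begin{thm}\label{t:1}
Let $u\geq0$ and $\beta\in\{1,2\}$. Let $\log T$ be uniformly distributed in $[t_0,t_0+\sqrt\tau]$, where $t_0=t_0(\ep)\geq 0$ and $t_0/\tau\to u$ as $\ep\to0$. Given $X$ and $T$, let $\mu_{X,T}$ be the distribution of $g-g_{\rm cl}$ as a function of $\theta$. Let $\mathcal N_p$ be the Gaussian distribution with
\begin{equation}\label{eq:main}
\text{mean}\ \ -\Big(\frac2\beta-1\Big)\,pq\,e^{-u},\qquad
\text{variance}\ \ \frac2\beta\,p^2q^2\,\big(1+W(u)\big),
\end{equation}
where
\begin{equation}\label{eq:W}
W(u)=2\sum_{m\geq1}\int_0^{u/m}\lambda\,e^{-\lambda-2(u-m\lambda)}\,d\lambda .
\end{equation}
Then, with $d_L$ denoting the L\'evy distance,
\[
\lim_{\ep\to0}\ \limsup_{n\to\infty}\ \EE_{X,T}\;d_L(\mu_{X,T},\mathcal N_p)=0 .
\]
\end{thm}

The Ehrenfest time is $\log T$, so $u$ is its ratio to the dwell time. The theorem contains three statements.

For $u=0$, which allows energies growing faster than any power of $\tau$, \eqref{eq:main} is the prediction of random matrix theory. For equal leads we get the weak localization correction $-1/4$ when $\beta=1$, and the universal conductance fluctuations $1/(8\beta)$.

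For $u>0$, weak localization is reduced by the factor $e^{-u}=\lim T^{\delta-1}$ predicted by Aleiner and Larkin \cite{AL}. This is the ratio of the fractal Weyl count $T^\delta$ to the usual count $T$. Nonnenmacher and Zworski \cite{NZ} found the same ratio in the Fano factor of a Walsh model.

Finally, the variance depends on $u$:
\[
W(u)\sim\frac{\pi^2}{6}u^2\quad(u\to0),\qquad W(u)\longrightarrow1\quad(u\to\infty).
\]
Brouwer and Rahav \cite{BR} predicted a variance independent of the Ehrenfest time. We recover both of their terms, and they add up to the $1$ in \eqref{eq:main}. In constant curvature there is a third term, which doubles the variance deep in the classical regime.

To our knowledge neither weak localization nor universal conductance fluctuations had been proved for a ballistic system. The result has its limits. The genus tends to infinity first, as in the work on spectral statistics in \cite{Ru,Na}, and the statement concerns typical energies and random fluxes. A single fixed cavity is not covered. We also obtain no lower bound for the number of resonances, which is the other problem raised in \cite{NZ}.

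\subsection{Organization of the paper}
In \S\ref{s:back} we recall the physical predictions and earlier work. In \S\ref{s:cl} we count gaps of the limit set and closed geodesics, uniformly in $\ep$. In \S\ref{s:tr} we write $g-g_{\rm cl}$ as a sum over closed geodesics and let $n\to\infty$. In \S\ref{s:high} we evaluate that sum at high energy and prove Theorem~\ref{t:1}.

\section{Motivation and background}\label{s:back}

\subsection{Transport through a chaotic cavity}
Baranger--Mello \cite{BM} and Jalabert--Pichard--Beenakker \cite{JPB} modelled the scattering matrix of a chaotic cavity by the circular ensembles. With $pN$ and $qN$ channels and $N\to\infty$, this gives $g-pqN$ the mean and variance in \eqref{eq:main} with $u=0$. Richter and Sieber \cite{RS} explained the mean by pairs of trajectories which run through a loop in opposite directions.

Such pairs need a time of order $\log T$ to form. That is the origin of the factor $e^{-u}$ \cite{AL,Ad}. Simulations showed no corresponding decay of the variance \cite{TTB,JS}. Brouwer and Rahav \cite{BR} accounted for this with two families of trajectories. Those with two separate encounters give $e^{-2u}$, and those winding around a periodic orbit give the rest. These derivations are formal: they select certain pairs of trajectories and treat the escape from the cavity as a random event.

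\subsection{Survey of related results}
The conductance to leading order and the shot noise were computed rigorously in \cite{NZ} for a Walsh-quantized baker's map. For hyperbolic surfaces, the bound $\Oo(T^\delta)$ on the number of resonances in a unit box at height $T$ is proved in \cite{GLZ}.

Rudnick \cite{Ru} and Naud \cite{Na} obtained the random matrix variance of smooth eigenvalue statistics on closed random surfaces of large genus. There the answer comes from the diagonal terms of the Selberg trace formula. In our formula the weight of a closed geodesic is itself an oscillatory integral over a set with fractal boundary, and most of the work goes into evaluating it.

Our surfaces are deformations of those of Brooks and Makover \cite{BMa}. For the latter, the Poisson law of short geodesics is in \cite{PT} and the law of the boundary lengths is in \cite{Ga}. We need a joint version, which we prove by the exploration method used in \cite{BCP}. The counting of paths in \S\ref{s:long} follows Bordenave \cite{Bo}. The use of renewal theory in \S\ref{s:cl} goes back to Lalley \cite{La}.

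\section{Classical dynamics}\label{s:cl}

In this section $\ep$ is small and all constants are independent of it.

\subsection{The hexagon group}
The universal cover of the convex core of $X$ is tiled by hexagons. The orientation preserving symmetries of the tiling form a group $\Gamma_\ep\simeq\ZZ_2*\ZZ_3$. It contains $\Gamma=\pi_1(X)$ with finite index. (The surface is connected with probability tending to $1$.) We call the components of the complement of the limit set $\Lambda$ \emph{gaps}. The geodesic joining the ends of a gap is its \emph{neck}.

Put a long side on the imaginary axis, centred at $i$. By the hexagon formula it ends on the necks of
\[
J_0=(-\rho,\rho),\quad J_\infty=\{|x|>1/\rho\},\qquad
\rho^{-1}-\rho=1/\sinh(\ep/2),\quad\rho\sim\ep/2 .
\]
Let $\mathsf L$ be the translation by $\ep$ along the neck of $J_\infty$, towards $1/\rho$. For $m\geq1$ put $t_m=\rho^{-1}\tanh(m\ep/2)$ and
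\[
\psi_m(x)=\frac1{\mathsf L^mx}=\frac{1+\rho^2t_mx}{x+t_m}.
\]
These maps send $[0,1]$ into itself, and the disc $\{|x-1|<3/2\}$ into a fixed compact subset of it. On that disc
\begin{equation}\label{eq:psi}
|\psi_m'(x)|=\big|\cosh(m\ep/2)(x+t_m)\big|^{-2}\leq\frac{C\ep^2}{\sinh^2(m\ep/2)}\leq \frac{C}{m^2}.
\end{equation}
For a word $w=m_1\dots m_j$ write $\psi_w=\psi_{m_1}\circ\dots\circ\psi_{m_j}$. The $m_i$ are the lengths of the successive runs of right and left turns in the tree dual to the tiling. As for ordinary continued fractions, we have two facts.
\begin{itemize}
\item Every gap other than $J_\infty$ can be written in exactly two ways as $\mathsf L^j\psi_w(J_0)$, with $j\in\ZZ$ and $w$ possibly empty.
\item The hyperbolic conjugacy classes of $\Gamma_\ep$ whose axis is not a neck correspond to the words of even length, up to rotation by an even number of places. We call these classes \emph{interior}.
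\end{itemize}

Consider $\cM_sf=\sum_m(-\psi_m')^s f\circ\psi_m$ on the Bergman space of the disc. As $\ep\to0$ we have $\psi_m\to1/(x+m)$. By \eqref{eq:psi}, $\cM_s$ converges to the transfer operator of the Gauss map, in trace norm and locally uniformly in $\Re s>1/2$.

We use the following properties of the limit operator \cite{Ma,Va}. At $s=1$ it has the simple eigenvalue $1$, with projection $f\mapsto((1+x)\log2)^{-1}\int_0^1f$, and the rest of its spectrum lies in a smaller disc. The derivative of this eigenvalue in $s$ is $-\pi^2/(6\log2)$. For $\Re s\geq1$, $s\neq1$, the spectral radius is less than $1$.

By Bowen's formula the leading eigenvalue of $\cM_s$ equals $1$ at $s=\delta$. Perturbation theory now gives, for every polynomial $f$,
\begin{equation}\label{eq:pole}
\sum_w|\psi_w'(0)|^sf(\psi_w(0))=\frac{R_\ep(f)}{s-\delta}+H_\ep(s),\qquad
R_\ep(f)\to\frac6{\pi^2}\int_0^1f .
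\end{equation}
Here $H_\ep$ is holomorphic and uniformly bounded in a fixed neighbourhood of any given compact subset of $\{\Re s=1\}$, for $\ep$ small.

\begin{lem}\label{l:ren}
We have $\ep\tau\to\pi^2/3$. Let $\nu_t$ be the measure on $[0,1]\times\RR$ which puts mass $|\psi_w'(0)|^\delta$ at each point $(\psi_w(0),t+\log|\psi_w'(0)|)$. Then $\nu_t$ is locally bounded, uniformly in $t\in\RR$ and $\ep$. It converges vaguely to $6/\pi^2$ times Lebesgue measure when $\ep\to0$ and $t\to\infty$ in any manner.
\end{lem}

\begin{proof}
Since $\Lambda$ has measure zero, the lengths of the intervals $\psi_w(J_0)$ add up to $2+o(1)$. These lengths are $(1+o(1))\ep|\psi_w'(0)|$, so \eqref{eq:pole} at $s=1$ gives the first claim.

Let $F$ be integrable with compactly supported Fourier transform. By Fourier inversion, $\nu_t(f\otimes F)$ is an integral of \eqref{eq:pole} over a bounded part of the line $\Re s=\delta+0$. The pole contributes $R_\ep(f)\int_{-\infty}^tF$. The functions $H_\ep$ form a normal family, so their contribution is bounded, and it tends to zero uniformly by the Riemann--Lebesgue lemma. Taking $f=1$ and a Fej\'er kernel for $F$ gives the local bound. These test functions then determine the vague limit.
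\end{proof}

\subsection{Distribution of gaps}
Take a geodesic with ends in $\Lambda$ and move it to the imaginary axis. We write boundary points as $x=\pm e^y$ and call the sign the \emph{side}. From now on $|J|$ is the length of a gap in the variable $y$, and $y_J$ is its midpoint. Let $b(y)$ be the largest harmonic measure of a gap, seen from $ie^y$. By Harnack's inequality $b$ varies by a bounded factor on unit intervals.

\begin{prop}\label{p:gaps}
We have $b\geq c\ep$, and the following holds.

{\rm(a)} An interval of length $d\leq1$ meets at most $C+C\ep(d/r)^\delta$ gaps with $|J|\geq r$.

{\rm(b)} Let $F$ range over a bounded equicontinuous family supported in a fixed compact subset of $\RR\times(0,\infty)$. Then on each side, uniformly in $y_0$, in the geodesic and in $k\geq\tau^3$,
\[
\sum_J|J|\,F(y_J-y_0,k|J|)=\frac{k^{\delta-1}}\tau
\Big(\iint F(y,r)\,\frac{dy\,dr}r+o(1)+\Oo(b(y_0))\Big).
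\]
\end{prop}

\begin{proof}
Let $m_z$ be harmonic measure seen from $z\in\HH$. After applying an element of $\Gamma_\ep$, the gap of largest measure is $J_\infty$. Call that measure $\vartheta/\pi$. Every point of a hexagon is within distance $\log(1/\ep)+C$ of a neck, so $\vartheta\geq c\ep$.

Parametrize the complement of $J_\infty$ by $x=\rho^{-1}\tanh\rho v$. Then $\mathsf L$ is the translation of $v$ by $\ep/2\rho=1+o(1)$, and $m_z=P(v)\,dv$ with
\[
P(v)=\frac\rho\pi\,\frac{\sin\vartheta}{\cosh2\rho(v-v_0)-\cos\vartheta}
\]
for some $v_0$. As $\vartheta\geq c\rho$, both $P$ and $(\log P)'$ are bounded. The set $\{P\leq\ep^{3/2}\}$ contributes $o(1)$ to $\int P^\delta$, and elsewhere $P^\delta=(1+o(1))P$.

The gap $J=\mathsf L^j\psi_w(J_0)$ has measure
\[
m_z(J)=(1+o(1))\,\ep\,|\psi_w'(0)|\,P(v),\qquad v\in J.
\]
By Lemma~\ref{l:ren} at most $Cr^{-\delta}$ words satisfy $|\psi_w'(0)|\geq r$. Summing over $j$, at most $1+C\ep r^{-\delta}$ gaps have $m_z(J)\geq r$. Choosing $z$ above the interval, at a height comparable to its Euclidean length, gives (a).

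For (b) take $z=ie^{y_0}$ and consider
\[
\tau k^{1-\delta}\sum_Jm_z(J)\,\widetilde F\big(J,\log(k\,m_z(J))\big),
\]
where $\widetilde F$ is a test function on $\partial\HH\times\RR$. On its support $k^{1-\delta}m_z(J)=(1+o(1))m_z(J)^\delta$. So the sum equals
\[
\frac{\tau\ep}2\sum_j\sum_w|\psi_w'(0)|^\delta P^\delta\widetilde F+o(1).
\]
For the $j$ with $P\geq\ep^{3/2}$ we apply Lemma~\ref{l:ren}, with $t=\log(k\ep P)\to\infty$. The other $j$ contribute $o(1)$. Since $\frac{\tau\ep}2\cdot\frac6{\pi^2}\to1$, the sum is the integral of $\widetilde F$ against $m_z\otimes d\eta$ outside $J_\infty$, up to $o(1)$. Including $J_\infty$ changes this by $\Oo(b(y_0))$. Finally, $dm_z=dy/(2\pi\cosh(y-y_0))$ gives (b).
\end{proof}

For a wave number $k>0$ put
\[
a_J=\min(|J|,1/k,1),\qquad\Sigma_k(y)=k\sum_Ja_J^2,
\]
where the sum is over the gaps meeting $[y-3,y+3]$ on either side. These gaps satisfy $\min(|J|,1)\leq Cb(y)$. Integrating (a) in $r$ gives
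\begin{equation}\label{eq:Sigma}
\Sigma_k(y)\leq C\,b(y)\min(1,k),\qquad
\Sigma_k(y)\leq C\ep k^{\delta-1}\quad\text{if }k\geq\tau^3 .
\end{equation}
If we keep only the gaps with $k|J|\notin[1/A,A]$, the second bound improves by the factor $C(A^{-1/2}+\ep)$.

\subsection{Closed geodesics}
We write $\sum'$ for the sum over interior classes $\gamma$ in which the $j$-th power of a primitive class has weight $1/j$. Equivalently, $\sum'=\sum_{d\geq1}d^{-1}\sum_{|w|=2d}$. Let $\ell$ be the translation length of $\gamma$, and put
\[
\lambda=\ell/\tau,\qquad B=\ep(m_1+\dots+m_{2d}).
\]
Two steps $\psi_m\circ\psi_{m'}$ contract $[0,1]$ by a factor $3$ at least, so $\ell\geq d\geq1$. The axis crosses $B/\ep$ long sides per period, so $B\leq\ell$.

\begin{lem}\label{l:geo}
{\rm(a)} If $F$ is piecewise continuous on $[0,\infty)$ with polynomial growth, then
\[
\psum\lambda e^{-\ell}F(\lambda)\longrightarrow\int_0^\infty F(\lambda)e^{-\lambda}d\lambda .
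\]
Also $\sum'_{\ell\leq R}\ell e^{-\ell}\leq CR$ for all $R$, and $\sum'e^{-\ell}\leq C\log\tau$.

{\rm(b)} $\sum'e^{-\ell}(\ell^{-1}+\tau^{-1/2})B(1+B)^4\leq C\tau^{-1/2}\log^5\tau$.

{\rm(c)} Along the axis of $\gamma$ we have $\int_0^\ell b\leq CB$, and every gap satisfies $|J|\leq\min(\ell,C(1+B))$.
\end{lem}

\begin{proof}
(a) The fixed point formula for $\tr\cM_s^{2d}$ gives
\[
\psum\frac{e^{-s\ell}}{1-e^{-\ell}}=-\log\det(1-\cM_s^2)=-\log(s-\delta)+h_\ep(s),
\]
where $h_\ep$ is holomorphic and uniformly bounded near $s=1$. Take $s=1$ to get the last bound. Differentiate and take $s=1+1/R$ to get the middle one. At $s=1+\zeta/\tau$, $\zeta>-1$, the derivative shows that the Laplace transforms of the measures in (a) converge to $1/(1+\zeta)$.

(b) The leading eigenvalue of $\cM_1$ is at most $1-c/\tau$. By bounded distortion, $\sum_{|w|=j}\sup_{[0,1]}|\psi_w'|\leq Ce^{-cj/\tau}$. By \eqref{eq:psi}, $\sum_m(\ep m)^i\sup|\psi_m'|\leq C\ep\log\tau$ for $1\leq i\leq5$. We expand the powers of $B$ and cut the word at the distinguished digits, of which there are at most five. This gives
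\[
\sum_{|w|=2d}e^{-\ell}B(1+B)^4\leq Ce^{-cd/\tau}\sum_{j=1}^5(d\ep\log\tau)^j .
\]
It remains to use $\ell\geq d$ and to sum over $d$.

(c) The neck nearest to a point of a hexagon is one of the three necks of that hexagon, as we see by reflecting in the long sides. The harmonic measure of $J$, integrated along the whole axis, equals $|J|/2$. Hence $\int_0^\ell b\leq\frac12\sum|J|$, summed modulo $\gamma$ over the necks of the hexagons crossed by the axis.

Now $|J|$ is the length of the projection of the neck on the axis. By symmetry it is also the length of the projection of the axis on the neck. So $|J|\leq\ep(n_J+1)$, where $n_J\geq1$ counts the long sides which end on that neck and are crossed by the axis. Since $\sum n_J=2B/\ep$, the first claim follows. Translates of a gap are disjoint, so $|J|\leq\ell$. If $|J|\geq1$ then $b\geq c$ along $J$, which gives the other bound.
\end{proof}

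\section{A trace formula for the conductance}\label{s:tr}

\subsection{The contribution of a closed geodesic}
Let $\Omega_1,\Omega_2$ be the unions of the gaps lying over the two leads. We use standard facts from scattering theory \cite{Bor,DFP}. The operator $S_\theta(s)$ is meromorphic in $s$ and unitary on $\Re s=\frac12$. For $\Re s>1$, $x\in\Omega_2$, $x'\in\Omega_1$, its kernel is
\begin{equation}\label{eq:S}
c(s)\sum_{\gamma\in\Gamma}\theta(\gamma)\frac{|\gamma'(x')|^s}{|x-\gamma x'|^{2s}},
\qquad|c(\tfrac12+iT)|^2=\frac{T\tanh\pi T}\pi .
\end{equation}

Suppose for the moment that \eqref{eq:S} converges at $s=\frac12+iT$. We square it, unfold one sum, and split the other into conjugacy classes. The identity contributes
\[
|c|^2\iint_{(\Omega_2\times\Omega_1)/\Gamma}\frac{dx\,dx'}{|x-x'|^2}=g_{\rm cl}.
\]
The class of $\gamma=\gamma_0^r$, with $\gamma_0$ primitive in $\Gamma$ and $r\geq1$, contributes $\theta(\gamma)g_\gamma$, where
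\[
g_\gamma=|c|^2\iint_{(\Omega_2\times\Omega_1)/\langle\gamma_0\rangle}
\frac{|\gamma'(x')|^s\,dx\,dx'}{|x-\gamma x'|^{2s}|x-x'|^{2\bar s}} .
\]
Normalize $\gamma_0x=e^\ell x$, and put $L=r\ell$, $x=\pm e^y$, $x'=\pm e^{y'}$, $D=y-y'$. Let $\sh=|\sinh|$ if $x,x'$ are on the same side and $\sh=\cosh$ if not. Define
\begin{equation}\label{eq:phi}
\phi(D)=2\log\frac{\sh(D/2)}{\sh((D-L)/2)},\qquad
|\phi'(D)|=\frac{\sinh(L/2)}{\sh(D/2)\,\sh((D-L)/2)} .
\end{equation}
With $\sigma$ the indicator function of $\Omega_1$, we find
\begin{equation}\label{eq:G}
\begin{gathered}
g_\gamma=\frac{\tanh\pi T}{4\pi\sinh(L/2)}\,G,\\
G=\sum_{\pm,\pm}\int_0^\ell\!\!\int_\RR(1-\sigma(x))\sigma(x')\,T|\phi'(D)|e^{iT\phi(D)}dy'dy .
\end{gathered}
\end{equation}

The integral converges absolutely. Indeed, neither $x'$ nor $\gamma x'$ lies in the gap of $x$, so the singularities at $D=0,L$ only cost the logarithm of the distance from $y$ to $\Lambda$. Proposition~\ref{p:gaps}(a) gives, for every labelling $\sigma$,
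\begin{equation}\label{eq:crude}
|g_\gamma|\leq CTL(L+\tau)e^{-L/2}.
\end{equation}
The same bound holds for the integral over any subset.

\subsection{Long orbits}\label{s:long}
The series \eqref{eq:S} does not converge on the critical line, so the computation needs a justification. Until the end of this section $\ep$ and $T>0$ are fixed, and constants may depend on them. The conditioning does not affect statements which hold with probability tending to $1$, so we ignore it in this subsection.

The gluing is described by a cubic ribbon graph. A \emph{path} is always non-backtracking, and a \emph{cycle} is a simple closed path. We realize $\theta$ by independent uniform variables on the edges.

\begin{prop}\label{p:trace}
For every $\eta>0$,
\[
\lim_{R_0\to\infty}\limsup_{n\to\infty}\ \PP_{X,\theta}\Big(\Big|g-g_{\rm cl}-
\sum_{|c|\leq R_0}\sum_{r\geq1}\theta(c)^rg_{c^r}\Big|>\eta\Big)=0,
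\]
where $c$ runs over the oriented cycles with at most $R_0$ edges.
\end{prop}

For a path $w$, let $d(w)$ be the distance between the geodesics carrying the first and last long sides crossed by a lift of $w$. It depends only on the sequence of turns and is unchanged by reversal. It is at least $\ep(|w|-1)$, and at least the sum of its values on disjoint subpaths. Fix $\alpha\in(\delta,1)$. The sum of $e^{-\alpha d(w)}$ over all sequences of turns is finite, since $\delta$ is the exponent of convergence of $\Gamma_\ep$.

Let $\mathcal T$ be the event that every ball of radius $c_0\log n$ contains at most one cycle. For $c_0$ small, $\PP(\mathcal T)\to1$ \cite{Bo}. Call two paths \emph{matched} if together they use every edge an even number of times. If they are not matched, then $\EE\,\theta(w)\overline{\theta(w')}=0$.

\begin{lem}\label{l:count}
Fix $K$ and $j\leq1$. Then
\[
\EE\Big(1_{\mathcal T}\sum e^{-\alpha(d(w)+d(w'))/2}\Big)\leq n^j(\log n)^{C},
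\]
where the sum is over the matched pairs of paths of length at most $K\log n$ whose union has Euler characteristic $\chi\leq j$.
\end{lem}

\begin{proof}
The vertices of degree three in the union, together with the ends of the paths, cut the union into at most $8-3\chi$ chains. Each chain is traversed at least twice, so the weight is at most $\prod e^{-\alpha d(\text{chain})}$. Summing over the turns in a chain costs a constant. There are at most $2K\log n$ chains, so the number of ways to join them is at most $(C\log n)^{2(8-3\chi)}$. The expected number of copies of a given union is at most $2(6n)^\chi$.

On $\mathcal T$, two vertices are joined by $\Oo(\log n)$ paths of length at most $c_0\log n$. Cutting $w$ and $w'$ into pieces of that length shows that a given union carries at most $(\log n)^{C_K}$ pairs. The sum over $\chi\leq j$ is now a geometric series.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:trace}]
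Cut the boundary at infinity of $X$ into $6n$ arcs, one behind each short side. The terms of \eqref{eq:S} connecting two arcs are indexed by the paths between their hexagons.

To each oriented edge attach the disc whose diameter is the interval at infinity ahead of it. Each turn maps such a disc compactly into the previous one. Let $\cL(s)$ be the usual transfer operator on the direct sum of the Bergman spaces of these discs: the sum over turns of the compositions, weighted by $\theta$ and by the $s$-th power of the derivative. After two edges of a path, the initial arc lies at a positive distance outside the disc. The final arc lies compactly inside the disc of the last edge but one. Hence the paths with $j+3$ edges contribute $E\cL^jF$ to $\Pi_2S_\theta\Pi_1$, where $E$ and $F$ are holomorphic near $\{\Re s\geq\frac12,\ \operatorname{Im}s>0\}$ with Hilbert--Schmidt norms $\Oo(\sqrt n)$. All of these together contribute $E(1-\cL)^{-1}F$, and this identity continues meromorphically.

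At $s=\frac12+iT$, bounded distortion shows that the term of $\cL^j$ belonging to $w$ has Hilbert--Schmidt norm at most $Ce^{-d(w)/2}\leq Ce^{-cj}e^{-\alpha d(w)/2}$. For $j=\Oo(\log n)$, Lemma~\ref{l:count} gives
\[
\EE\,1_{\mathcal T}\|\cL^j\|_{\rm HS}^2\leq e^{-2cj}n(\log n)^C .
\]
Take $R=\lfloor K\log n\rfloor$ with $K$ large. With probability tending to $1$ we have $\|\cL^j\|\leq n^{-3}$ for $R\leq j<2R$. Then $\sum_j\cL^j$ converges, and $E\sum_{j\geq R}\cL^jF$ is $o(1)$ in trace norm. Since $\|\Pi_2S_\theta\Pi_1\|\leq1$, dropping these terms changes $g$ by $o(1)$.

We unfold the remaining finite sum as before:
\[
g=g_{\rm cl}^R+\sum_{\{\gamma\}}\theta(\gamma)g_\gamma^R+o(1).
\]
The superscript means that the integral is restricted to the pairs $(x,x')$ for which both paths have been kept. Only closed paths of length $\Oo(R)$ occur. Moreover $|g_{\rm cl}-g_{\rm cl}^R|\leq Cne^{-cR}=o(1)$, and $|g_\gamma^R|\leq Ce^{-\alpha L/2}$ by \eqref{eq:crude}.

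If a closed path is not a power of a cycle, its union with any closed path has $\chi\leq-1$. By Lemma~\ref{l:count} the sum over all such paths has mean square $o(1)$ on $\mathcal T$.

The expected number of cycles with a given sequence of turns is bounded. So the cycles with $|c|>R_0$ contribute a quantity which is small as $R_0\to\infty$: in mean square for $r=1$, by orthogonality, and in absolute value for $r\geq2$. For $|c|\leq R_0$ we have $g^R_{c^r}-g_{c^r}\to0$ by dominated convergence.
\end{proof}

\subsection{The limit of large genus}
It remains to find how the two leads are arranged around a short cycle. Let $\varrho$ be the rotation of the half-edges around the vertices and let $\iota$ be the matching. The funnels correspond to the \emph{faces}, that is, to the cycles of $\varrho\iota$.

\begin{lem}\label{l:labels}
Prescribe a bounded number of edges, and let $h_0,\dots,h_{a+a'}$ be distinct unmatched half-edges. The probability that the face of $h_0$ contains $h_1,\dots,h_a$ and none of the others tends to $\int_0^1p^a(1-p)^{a'}dp$.
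\end{lem}

\begin{proof}
We reveal the face of $h_0$ one edge at a time. Let $H$ be the current set of unmatched half-edges. Apart from completed faces, the known part of $\varrho\iota$ consists of segments indexed by $H$: segment $x$ starts at $\varrho x$ and ends at $\pi x$, where $\pi$ is a permutation of $H$. A segment is \emph{marked} if it contains some $h_i$. Initially the $h_i$ lie in different segments.

Suppose that the segment containing $h_0$ ends at $h$, and choose $x=\iota h$ uniformly in $H\setminus\{h\}$. Then segment $x$ is appended to the segment of $h_0$, which completes the face if the two coincide. Also segment $h$ is appended to segment $\pi^{-1}x$. Call the step \emph{fair} if segment $h$ is unmarked. At a fair step each marked segment, including that of $h_0$, is chosen with probability $1/(|H|-1)$, and marked segments merge in no other way.

Call $x$ \emph{special} in any of the following cases: one of the segments $x,\pi^{\pm1}x$ is marked; $x$ lies on a cycle of $\pi$ of length at most two; $x=\pi^jh$ with $|j|\leq3$. A choice which is not special only lengthens marked segments, and it is followed by a fair step.

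The number of cycles of $\pi$ of length at most two increases only when $x=\pi^jh$ with $|j|\leq3$, and then by at most two. As long as $|H|\geq\eta n$, it therefore stays below $\log n$ with probability $1-o(1)$. Special choices then have probability $\Oo(\log n/n)$. So with probability $1-o(1)$ the first choice is not special and no two consecutive choices are special. In that case all special choices are made at fair steps.

The face is completed before $|H|<\eta n$ with probability $1-\Oo(\sqrt\eta)-o(1)$. Hence, in the limit, the marked segments are chosen in a uniformly random order until the segment of $h_0$ is chosen. The probability in question tends to $a!\,a'!/(a+a'+1)!$, which is the stated integral.
\end{proof}

Consider the following model. Choose $p$ uniformly in $[0,1]$. Take a Poisson family of unoriented cycles $c$, whose types are hyperbolic classes of $\Gamma_\ep$ up to inversion. For interior types the intensity is $\frac12\sum'$. For the boundary type of length $m\ep$ it is $1/m$ if $m\ep\geq\ep^{-2}$, and zero otherwise. For each $c$, of type $\gamma$, label the gaps modulo $\langle\gamma\rangle$ independently, with $\sigma=1$ having probability $p$. Define $g_{c,r}$ by \eqref{eq:G}, where $\ell$ is the length of $\gamma$. With independent uniform $\theta_c$, put
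\begin{equation}\label{eq:Y}
Y=\sum_c\sum_{r\geq1}2\Re\big(\theta_c^{\,r}g_{c,r}\big).
\end{equation}
The series converges in probability by \eqref{eq:crude}.

\begin{prop}\label{p:limit}
As $n\to\infty$, the pair $(p,\mu_{X,T})$ converges in distribution to the pair formed by $p$ and the distribution of $Y$ as a function of $(\theta_c)$.
\end{prop}

\begin{proof}
Decorate each cycle of length at most $R_0$ with the labels of the gaps within a fixed distance of it. We compute the joint factorial moments of the numbers of decorated cycles, multiplied by $p^j$.

Configurations in which the neighbourhoods meet, or contain a further cycle, have negative Euler characteristic and contribute $\Oo(1/n)$. The expected number of cycles with a marked oriented edge and a given sequence of turns tends to $1$, and these expectations factorize for disjoint cycles. This gives the intensities above.

Once the neighbourhoods are prescribed, distinct gaps correspond to distinct segments. The only exception is the gap bounded by a boundary cycle, whose label is $0$ with probability tending to $1$; in the model we give it this label. The factor $p^j$ is the probability that $j$ further random half-edges lie in the marked face. By Lemma~\ref{l:labels} the moments converge to those of the model, and they determine it. The conditioning deletes the short boundary cycles.

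The integral \eqref{eq:G} converges uniformly in the labels, and the holonomies of disjoint cycles are independent. Proposition~\ref{p:trace} completes the proof.
\end{proof}

\section{Conductance at high energy}\label{s:high}

We now let $\ep\to0$ in \eqref{eq:Y}, with $p\in(0,1)$ fixed. Constants are again independent of $\ep$. Discarding a proportion $o(1)$ of the energies, we may assume that $\log T$ ranges over a union of about $\sqrt\tau$ consecutive intervals $[t,t+1]$, with $t\in\ZZ$ and $t\geq4\log\tau$. We have $t/\tau\to u$.

\subsection{Decomposition of the integral}
Fix an interior class $\gamma$ and $r\geq1$, and write $\xi=\sigma-p$. Insert in \eqref{eq:G} a cutoff $\kappa(\phi/R)$, with $\kappa\in C_c^\infty(\RR)$ equal to $1$ near zero, and let $R\to\infty$.

Counting both relative signs, $\phi$ takes almost every real value exactly twice. The integral of the kernel in one variable is therefore $2T\int e^{iT\phi}\kappa(\phi/R)\,d\phi$, which tends to zero. So we may replace $(1-\sigma(x))\sigma(x')$ by $-\xi(x)\xi(x')$. Since $\phi(L-D)=-\phi(D)$, it follows that $G$ is real.

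For a cutoff $\chi(D)$ and two gaps put
\[
K(J,J')=\int_J\int_{J'}\chi(D)\,T|\phi'(D)|e^{iT\phi(D)}\,dy'\,dy .
\]
Summing over the translates of $J'$ gives a matrix $K_{JJ'}$ indexed by the gaps modulo $\gamma$. The corresponding part of $G$ is $Q=-\sum\xi_J\xi_{J'}K_{JJ'}$. By independence, $\EE_\xi Q=-pq\tr K$ and
\begin{equation}\label{eq:chaos}
\begin{split}
\EE_\xi|Q|^2={}&p^2q^2\Big(\sum|K_{JJ'}|^2+\sum K_{JJ'}\overline{K_{J'J}}+|\tr K|^2\Big)\\
&+\Oo\Big(\sum|K_{JJ}|^2\Big).
\end{split}
\end{equation}

Take a partition of unity $1=\chi_{\rm sing}+\sum_{j\in\ZZ}\chi_j$ with uniformly bounded derivatives, where $\chi_j$ is supported in $|D-j|\leq1$. For opposite sides $\chi_{\rm sing}=0$. For equal sides $\chi_{\rm sing}$ is supported within $1/4$ of $\{0,L\}$ and equals $1$ within $1/8$ of that set. By \eqref{eq:phi}, on the support of $\chi_j$ and for $T\asymp e^t$,
\[
T|\phi'|\asymp k_j:=e^{\,t-\dist(j,[0,L])},\qquad|\phi^{(i)}|\leq C_i|\phi'| .
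\]
We write $G=G_{\rm sing}+\sum_jG_j=G_{\rm sing}+G_{\rm low}+G_{\rm high}$, where $G_{\rm high}$ collects the pieces with $k_j\geq\tau^3$.

\begin{lem}\label{l:size}
There is a function $\mathcal E(\gamma)\geq0$, independent of $r$, with $\sum'e^{-\ell}\mathcal E=\Oo(\tau^{-1/3})$ and
\[
\EE_{T,\xi}|G-G_{\rm high}|^2\leq\mathcal E(\gamma),\qquad
\EE_{T,\xi}|G_{\rm high}|^2\leq Cr^2\lambda(1+\lambda)^4 .
\]
\end{lem}

\begin{proof}
\emph{One piece.} Let $k=k_j$. If $k\geq1$, repeated integration by parts writes the kernel as $\Phi''+\Oo(k^{-N})$. Both terms are supported in the support of $\chi_j$, and $|\Phi^{(i)}|\leq Ck^{i-1}$. The integral of $\Phi''(y-y')$ over $J\times J'$ is a second difference of $\Phi$. For the remainder, and for $k\leq1$, we use the area of the region of integration and Lemma~\ref{l:geo}(c). In all cases
\[
|K(J,J')|\leq C\mu_j\,k\,a_Ja_{J'},\qquad\mu_j=1+\frac B{1+k}.
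\]
Since $|J'|\leq\ell$ and $\ell\geq1$, only boundedly many translates of $J'$ contribute to $K_{JJ'}$. Therefore
\begin{equation}\label{eq:piece}
\begin{gathered}
\sum|K_{JJ'}|^2\leq C\mu_j^2\int_0^\ell\Sigma_k(y)\Sigma_k(y-j)\,dy,\\
|\tr K|\leq C\mu_j\,k\sum_{|J|\geq\dist(j,\ell\ZZ)-1}a_J^2 ,
\end{gathered}
\end{equation}
with the last sum taken modulo $\gamma$.

\emph{Low pieces.} By \eqref{eq:Sigma}, \eqref{eq:chaos}, \eqref{eq:piece} and Lemma~\ref{l:geo}(c), $\EE_\xi|G_j|^2$ is at most
\[
C\min(1,k_j)^2(1+B)^2\Big(\int_0^\ell b(y)b(y-j)\,dy+B^2\,1_{\dist(j,\ell\ZZ)\leq C(1+B)}\Big).
\]
When $t$ varies and $k_j$ is kept fixed, $j$ runs over about $\sqrt\tau$ consecutive integers. As $b$ has period $\ell$, the average of the bracket is at most $C(\ell^{-1}+\tau^{-1/2})B^2(1+B)$. The sum of $\min(1,k_j)$ over the low pieces is $\Oo(\log\tau)$. By Minkowski's inequality
\[
\EE_{T,\xi}|G_{\rm low}|^2\leq C\log^2\tau\,(\ell^{-1}+\tau^{-1/2})B^2(1+B)^3 ,
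\]
and Lemma~\ref{l:geo}(b) applies.

\emph{The singular piece.} We treat $D=0$; the point $D=L$ is the same. For $J'=J$ take $\phi$ as the variable. The amplitude is then $(|J|-|D|)_+\chi_{\rm sing}(D)\kappa(\phi/R)$. Its second derivative in $\phi$ is a measure of mass $\Oo(|J|)$, so $|K(J,J)|\leq C|J|/T$.

For $J'\neq J$ decompose dyadically, $|D|\asymp d$, and put $k=T/d$. Both variables are now confined to intervals of length $\Oo(d)$. The argument above gives $|K(J,J')|\leq Cka_Ja_{J'}$. By Proposition~\ref{p:gaps}(a), the gaps meeting an interval of length $d$ satisfy
\[
k\sum a_J^2\leq Ck^{-1}(1+\ep T^\delta)\leq C\ep d.
\]
So this dyadic piece has $\sum|K_{JJ'}|^2\leq C\ell\ep^2d$. It affects the trace only through gaps with $|J|\geq\ell-1/4$. There are at most two of those, and each gives $\Oo(d/T)$. Summing over $d$,
\[
\EE_\xi|G_{\rm sing}|^2\leq C(\ell\ep^2+\ell^2T^{-2}).
\]
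By Lemma~\ref{l:geo}(a) this can be included in $\mathcal E$.

\emph{High pieces.} Here $\mu_j\leq1+\lambda$. If $\dist(j,\ell\ZZ)>2$, only gaps with $|J|\geq1$ enter the trace, which is then $\Oo(\mu_j\ell/k_j)$. By \eqref{eq:Sigma} and \eqref{eq:piece},
\[
\EE_\xi|G_j|^2\leq C(1+\lambda)^3\,\ell\ep^2k_j^{2\delta-2}\big(1+\ell\,1_{\dist(j,\ell\ZZ)\leq2}\big).
\]
The sum over the high pieces is at most $C(1+\lambda)^3\ell\ep^2(\tau+L)\leq Cr\lambda(1+\lambda)^4$.

The pieces are almost orthogonal in $T$. To see this, split them into boundedly many families, so that in each family the supports are at distance at least $1$ from each other and lie in one interval of monotonicity of $\phi$. For two pieces of a family, $e^t|\phi(D)-\phi(D')|\geq c\max(k_j,k_{j'})$. Majorize the average over $[e^t,e^{t+1}]$ by a smooth weight and integrate by parts in $T$. The scalar product of $G_j$ and $G_{j'}$ is $\Oo(\ell^2\max(k_j,k_{j'})^{-N})$. These terms add up to $\Oo(\ell^2L^2\tau^{-10})$.
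\end{proof}

\subsection{Gaps at the scale of the wavelength}
Fix a large $A$. Take $\omega\in C_c^\infty((1/2A,2A);[0,1])$, equal to $1$ on $[1/A,A]$, such that the derivatives of $\omega(e^y)$ are bounded independently of $A$. For $\lambda\in[1/A,A]$ define $G^\sharp$ by inserting in $G_{\rm high}$ the factor
\[
\omega(e^t|\phi'(D)||J|)\,\omega(e^t|\phi'(D)||J'|),\qquad x\in J,\ x'\in J' .
\]
For other $\lambda$ put $G^\sharp=0$.

Within a block $[e^t,e^{t+1}]$ this factor does not depend on $T$. So the last step of the proof of Lemma~\ref{l:size} applies to $G_{\rm high}-G^\sharp$. By the remark following \eqref{eq:Sigma}, for $\lambda\in[1/A,A]$ it gives the bound $CA^{-1/2}\lambda(1+\lambda)^4+o(1)$. For the other $\lambda$ we use Lemma~\ref{l:size} itself. By Lemma~\ref{l:geo}(a) and the Cauchy--Schwarz inequality, for $r=1,2$,
\begin{equation}\label{eq:sharp}
\lim_{A\to\infty}\limsup_{\ep\to0}\ \psum e^{-\ell}\big(\EE_{T,\xi}|G-G^\sharp|^2\big)^{a}=0,
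\qquad a=\tfrac12,\ 1 .
\end{equation}

The gaps in $G^\sharp$ are so small that we can linearize the phase. Put $D=y_J-y_{J'}$ and $k=T|\phi'(D)|$, and let $\chi_{\rm high}$ be the sum of the high cutoffs. Then
\begin{equation}\label{eq:lin}
\begin{gathered}
K^\sharp(J,J')=\chi_{\rm high}(D)\,e^{iT\phi(D)}f_Jf_{J'}+\Oo_A(k^{-2}),\\
f_J=\omega(e^t|\phi'(D)||J|)\,\frac{2\sin(k|J|/2)}{\sqrt k}.
\end{gathered}
\end{equation}
Only gaps with $k|J|\asymp_A1$ occur, and there are $\Oo_A(\ep k)$ of them per unit length. The variable $D$ ranges over an interval of length $\Oo_A(\tau)$, which contains $\Oo_A(1)$ periods. Hence the error in \eqref{eq:lin} is negligible in all the sums below.

Since $\int_0^\infty4\sin^2(r/2)\,r^{-2}dr=\pi$, Proposition~\ref{p:gaps}(b) says that on each side the masses $f_J^2$, placed at $y_J$, have density
\begin{equation}\label{eq:dens}
\frac{k^{\delta-1}}\tau\big(\pi+\Oo(1/A)+o(1)+\Oo_A(b(y))\big).
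\end{equation}
The last error disappears after summation over $\gamma$, because $\sum'e^{-\ell}B/\ell\to0$ by Lemma~\ref{l:geo}(b). We write $\approx$ for equality up to errors which, after applying $\sum'e^{-\ell}$, vanish when $\ep\to0$ and then $A\to\infty$.

Oscillating terms will be removed by the following observation. Consider a sum
\begin{equation}\label{eq:osc}
\sum_ic_i(Te^{-t})\,e^{iT\varphi_i},\qquad\sum_i\|c_i\|_{C^1[1,e]}=\Oo_A(1).
\end{equation}
Suppose that the frequencies $\varphi_i$ in any interval of length $\tau e^{-t}$ carry total norm $o(1)$. Then the sum tends to zero in mean square on $[e^t,e^{t+1}]$. Indeed, in the expansion of the square the pairs of close frequencies give $o(1)$, and the others give $\Oo_A(1/\tau)$ after one integration by parts.

\subsection{Conductance fluctuations}
Let $r=1$. We compute the terms of \eqref{eq:chaos} for $K^\sharp$.

Two pairs of gaps with the same classes modulo $\gamma$ have $D-D'\in\ell\ZZ$. If both contribute, their wave numbers are comparable:
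\[
\dist(D,[0,\ell])=\dist(D',[0,\ell])+\Oo_A(1).
\]
Since $\ell\to\infty$, either $D=D'$, or $D$ is within $\Oo_A(1)$ of $\frac\ell2\ZZ$. The second case concerns $\Oo_A(1)$ unit intervals and contributes $\Oo_A(\ell\ep^2)=o(1)$. The same bound holds for $\sum|K^\sharp_{JJ}|^2$.

\subsubsection{The direct term}
We apply \eqref{eq:dens} in both variables. There are four choices of sides, so
\[
\sum|K^\sharp_{JJ'}|^2\approx\frac{4\pi^2\ell}{\tau^2}\int\chi_{\rm high}^2\,k^{2\delta-2}dD
\approx4\pi^2\lambda\big(\lambda e^{-2u}+1-e^{-2u}\big).
\]
The first term comes from $0<D<\ell$, where $k\asymp T$. The rest comes from the two half-lines, on which $k$ decreases exponentially. By Lemma~\ref{l:geo}(a),
\begin{equation}\label{eq:direct}
\frac1{4\pi^2}\psum e^{-\ell}\sum|K^\sharp_{JJ'}|^2\longrightarrow e^{-2u}+(1-e^{-2u})=1 .
\end{equation}
These are the two contributions found in \cite{BR}.

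\subsubsection{The exchange term}
In $\sum K^\sharp_{JJ'}\overline{K^\sharp_{J'J}}$ the two pairs have $D+D'\in\ell\ZZ$. The argument above, applied to $D$ and $\ell-D'$, leaves only $D'=\ell-D$. The phase is then $e^{2iT\phi(D)}$. After summation over $\gamma$ we have a sum of the form \eqref{eq:osc}.

For $0<D<\ell$ we have $\phi=2D-\ell+\Oo(1)$, so a bounded range of frequencies confines $D$ to a bounded interval. Elsewhere $\phi=\pm\ell+\Oo(1)$, so it confines $\ell$ to a bounded interval. Both have weight $o(1)$, the second because the limit measure in Lemma~\ref{l:geo}(a) has no atoms. Hence the exchange term tends to zero in probability.

\subsubsection{The trace term}
Here $D\in\ell\ZZ\setminus\{0,\ell\}$. For $m\geq1$ the values $D=-m\ell$ and $D=(m+1)\ell$ have $k\asymp Te^{-m\ell}$. By \eqref{eq:dens} each of them contributes to $\tr K^\sharp$ a term $e^{iT\phi(D)}$ with amplitude
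\[
\chi_{\rm high}(D)\sum_Jf_J^2\approx2\pi\lambda\,e^{-(u-m\lambda)}\,1_{m\lambda<u}.
\]
The frequencies are
\[
\phi((m+1)\ell)=-\phi(-m\ell)=\ell+2e^{-m\ell}(1+o(1)).
\]
The off-diagonal terms of $|\tr K^\sharp|^2$ thus have frequency $\pm2\ell+o(1)$ or $\pm2e^{-m\ell}(1+o(1))$, where $m=\Oo_A(1)$ and $e^{-m\ell}\geq c\tau^3e^{-t}$. In both cases a range of frequencies of length $\tau e^{-t}$ confines $\ell$ to boundedly many bounded intervals. By \eqref{eq:osc} these terms disappear. The diagonal terms give, in probability,
\begin{equation}\label{eq:traceterm}
\frac1{4\pi^2}\psum e^{-\ell}|\tr K^\sharp|^2\longrightarrow
\int_0^\infty2\lambda\sum_{1\leq m<u/\lambda}e^{-2(u-m\lambda)}\,e^{-\lambda}d\lambda=W(u).
\end{equation}

\subsection{Weak localization}
Let $r=2$, so that $L=2\ell$ and $\EE_\xi G^\sharp=-pq\tr K^\sharp$. The trace now has a term at $D=\ell$, where $\phi=0$ and $k\asymp T$. By \eqref{eq:dens} this term is $\approx2\pi\lambda e^{-u}$. All the other terms have frequency $\pm2\ell+o(1)$ and disappear by \eqref{eq:osc}.

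The factor in front of $G$ in \eqref{eq:G} is asymptotic to $e^{-\ell}/2\pi$. Using \eqref{eq:sharp} with $a=\frac12$ and Lemma~\ref{l:geo}(a), we obtain
\begin{equation}\label{eq:WL}
\psum\EE_\xi\,g_{c,2}\longrightarrow-pq\,e^{-u}\quad\text{in probability.}
\end{equation}

\subsection{Summing up}
\begin{proof}[Proof of Theorem~\ref{t:1}]
By Proposition~\ref{p:limit} and dominated convergence in $T$ and $p$, it suffices to show for fixed $p$ that the distribution of $Y$ in $(\theta_c)$ tends to $\mathcal N_p$ in probability.

Boundary cycles have length at least $\ep^{-2}$, while $\log T=\Oo(1/\ep)$. By \eqref{eq:crude} their total contribution tends to zero. For interior cycles, Lemma~\ref{l:size} gives
\[
\EE_{T,\xi}\,g_{c,r}^2\leq Cr^2e^{-r\ell}v,\qquad v=\mathcal E+\lambda(1+\lambda)^4 .
\]
By Lemma~\ref{l:geo}(a), $\sum'e^{-3\ell/2}$ is bounded and $\sum'e^{-3\ell/2}v\to0$. By the Cauchy--Schwarz inequality the terms of \eqref{eq:Y} with $r\geq3$ tend to zero in $L^1$.

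For $r=2$ we have $\sum'\EE\,g_{c,2}^2\to0$. If $\beta=2$, these terms therefore tend to zero. If $\beta=1$, they add up to $\sum_c2g_{c,2}$. Given $T$, this Poisson sum has variance $2\sum'\EE_\xi g_{c,2}^2$, and its mean is the left hand side of \eqref{eq:WL}. So it tends to $-pq\,e^{-u}$.

For $r=1$ let $g^\sharp_c$ be defined by \eqref{eq:G} with $G^\sharp$ in place of $G$. Then $g_c^\sharp=(1+o(1))e^{-\ell/2}G^\sharp/2\pi$. By \eqref{eq:chaos}, \eqref{eq:direct} and \eqref{eq:traceterm},
\[
\psum\EE_\xi|g^\sharp_c|^2\longrightarrow p^2q^2(1+W(u))
\]
in probability, when $\ep\to0$ and then $A\to\infty$. Given $T$, the left hand side is the mean of $\sum_c2|g_c^\sharp|^2$.

By \eqref{eq:lin}, $\EE_\xi|G^\sharp|^2=\Oo_A(1)$. A polynomial of degree two in independent Bernoulli variables satisfies $\EE|Q|^4\leq C_p(\EE|Q|^2)^2$ \cite[Chapter 10]{OD}. Since $\ell\geq\tau/A$, it follows that $\sum'\EE_\xi|g_c^\sharp|^4\to0$. So the Poisson sum $\sum_c2|g_c^\sharp|^2$ concentrates at its mean, and its largest term tends to zero. With \eqref{eq:sharp} we conclude that, in probability,
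\[
\sum_c2g_{c,1}^2\longrightarrow p^2q^2(1+W(u)),\qquad\max_c|g_{c,1}|\longrightarrow0 .
\]
The variables $2\Re\theta_c$ are independent, bounded and centred, with variance $4/\beta$. The central limit theorem applied to $\sum_c2\Re(\theta_c)\,g_{c,1}$ finishes the proof.
\end{proof}

\begin{rem}
The term $W$ comes from trajectories which enter through a gap, wind $m$ or $m+1$ times around a closed geodesic, and leave by retracing their way in. The phase difference $T\phi(-m\ell)$ is the same for all gaps, because the hyperbolic cylinder is invariant under rotations. These trajectories therefore add up coherently. In variable curvature we expect the phase to depend on the gap and the term to disappear, leaving the value predicted in \cite{BR}. We have not proved this.
\end{rem}

\end{document}
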